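# Local minimizers of Onsager's hard-rod free energy are uniaxial

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every local minimizer of Onsager's free energy, with the original excluded-volume kernel $|p\times q|$, is either isotropic or axisymmetric and prolate, at every concentration. This answers a question of Ball and proves a conjecture of Yin, Zhang and Zhang. The result holds in every dimension $d\ge3$, for every even attractive kernel with nonincreasing Taylor coefficients. The main step shows that a stable state is determined by its second moment, even when the interaction has infinite rank.

## 1. The problem and the results

Onsager [10] described the orientations of long hard rods by a probability density $\rho$ on $S^2$ that minimizes

$$
\int\rho\log\rho\,dp+\frac\kappa2\iint|p\times q|\,\rho(p)\rho(q)\,dp\,dq. \tag{1}
$$

Here $dp$ is the uniform probability measure and $\kappa>0$ is proportional to the concentration. Onsager's calculation, like later ones such as [6], assumes that $\rho$ is symmetric about an axis.

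Ball [2] left open "whether for general kernels, and in particular for the Onsager kernel, local or global minimizers" are axisymmetric. On numerical evidence, Yin, Zhang and Zhang [15, Conjecture 3.4] conjectured that every local minimizer of (1) is axisymmetric, and that the global minimizer is prolate beyond the first bifurcation point $\kappa=32/\pi$.

### Previous results

For the Maier–Saupe kernel $1-(p\cdot q)^2$, the stationary equation is finite-dimensional. Fatkullin and Slastikov [4] and Liu, Zhang and Zhang [8] proved that all its critical points on $S^2$ are axisymmetric. Axisymmetry of stable critical points was proved with an added dipolar term by Zhou, Wang, Wang and Forest [16], and in all dimensions by Guan, Wang and Zhao [5].

Onsager's kernel has no such reduction. Vollmer [14] proved that the isotropic state is the only critical point for small $\kappa$, and that the branch bifurcating at $32/\pi$ is uniaxial near that point. Critical points need not be axisymmetric. Ball [2] constructed some with cubic symmetry for $\kappa>256/\pi$, and [15] gives icosahedral ones. The phase transition is discontinuous [13], so local bifurcation theory does not identify the minimizers. For the problem on the circle, see [3, 9]. To our knowledge, no nonconstant local or global minimizer of (1) had been proved to be axisymmetric.

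### Statement of results

Let $d\ge3$, and let $dp$ be the uniform probability measure on $S^{d-1}$. Throughout,

$$
K(t)=\sum_{n\ge1}c_nt^{2n},\qquad c_1\ge c_2\ge\cdots\ge0,\qquad 0<\sum_n c_n<\infty. \tag{2}
$$

Write $(Kh)(p)=\int K(p\cdot q)h(q)\,dq$ and

$$
F(\rho)=\int\rho\log\rho-\tfrac12\langle\rho,K\rho\rangle .
$$

For $0<s\le1$, the kernel $K(t)=\kappa\big(1-(1-t^2)^s\big)$ satisfies (2), since $c_1=\kappa s$ and $c_{n+1}=\frac{n-s}{n+1}c_n$. The case $d=3$, $s=\frac12$ gives (1) up to an additive constant. The case $s=1$ is Maier–Saupe.

A *local minimizer* is a probability density with finite $F$ that minimizes $F$ among the probability densities in some $L^\infty$-ball around it. This includes global minimizers, which exist by the direct method [2], and local minimizers in any $L^r$ norm.

Let $L^2_0$ be the space of real $L^2$ functions of mean zero. For a positive continuous function $V$, put

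$$
B_V(h,g)=\int\frac{hg}{V}-\langle h,Kg\rangle,\qquad B_V(h)=B_V(h,h).
$$

A *stable state* is a positive continuous probability density $\rho$ such that

$$
\log\rho-K\rho\ \text{ is constant},\qquad B_\rho\ge0\ \text{ on }L_0^2 . \tag{3}
$$

A density is *prolate* if $\rho(p)=R(p\cdot e)$ for a unit vector $e$ and an even function $R$ with $R'>0$ on $(0,1)$.

**Theorem 1.** *Every stable state, and in particular every local minimizer of $F$, is either constant or prolate. For Onsager's functional (1) with $\kappa>32/\pi$, every local minimizer is prolate.*

Thus both parts of the conjecture hold, and every non-axisymmetric or oblate critical point is unstable. The proof rests on the following rigidity statement.

**Theorem 2.** *For a given $K$, two stable states with the same second moment $\int p\otimes p\,\rho\,dp$ are equal.*

We obtain two further results. Let $L_{ij}=p_i\partial_j-p_j\partial_i$.

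**Theorem 3.** *At a prolate stable state with axis $e_1$, the null space of $B_\rho$ in $L^2_0$ is spanned by the rotation modes $L_{1j}\rho$, $2\le j\le d$, and at most one axisymmetric function.*

**Theorem 4.** *The global minimizer of (1) is unique up to rotation at every $\kappa$ at which the minimum value is differentiable. In particular this holds for all but at most countably many $\kappa$.*

We do not prove that the isotropic–nematic transition is the only exceptional value in Theorem 4.

### The method

Our argument has a parallel in the work of Balasubramanian, Banerjee and Rigollet [1], who study McKean–Vlasov equations on the circle in a sequence space. In their equation for the lowest mode, products of neighbouring modes are weighted by differences of consecutive kernel coefficients. Near a bifurcation point, the critical mode determines the others and passes its periodicity on to them. They also use a coefficientwise sign condition to force the higher modes of a minimizer to vanish.

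Here the sequence is that of the moment tensors. Identity (6) below is a second-variation counterpart of their lowest-mode equation. Its coefficient differences have one sign, and as a result the lowest moment determines all the others, with no smallness assumption. No theorem of [1] is used.

Three other ideas have precedents. Comparing a difference quotient with an average of two linearizations appears in Pacella and Weth [11]. Multiplying a ground state by coordinate functions goes back to Payne, Pólya and Weinberger [12]. The comparison of two rotation modes in Section 4 extends the mechanism of Ball's proof for the Maier–Saupe kernel [2].

## 2. Preliminaries

Define the moment tensors $M_n(h)=\int p^{\otimes2n}h(p)\,dp$, with the Euclidean tensor norm. Then $|M_n(h)|\le\|h\|_1$, and

$$
\langle h,Kh\rangle=\sum_{n\ge1}c_n|M_n(h)|^2\ge0. \tag{4}
$$

Contracting two indices of $M_{n+1}(h)$ gives $M_n(h)$. Hence $M_n(h)=0$ implies $M_k(h)=0$ for all $k\le n$.

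**Lemma 5.** *Every local minimizer is a stable state. Every stable state is $C^1$ and satisfies $B_\rho(L_{ij}\rho)=0$.*

*Proof.* Let $\rho$ be a local minimizer. Put $g=e^{K\rho}/\int e^{K\rho}$ and $H(\sigma)=\int\big(\sigma\log(\sigma/g)-\sigma+g\big)$. For a probability density $\sigma$ with $\sigma-\rho$ bounded,

$$
F(\sigma)-F(\rho)=H(\sigma)-H(\rho)-\tfrac12\langle\sigma-\rho,K(\sigma-\rho)\rangle\le H(\sigma)-H(\rho).
$$

Suppose $\rho\ne g$. Then both sets $A_\pm=\{\pm(\rho-g)>\delta\}$ have positive measure for some $\delta>0$. For small $\varepsilon>0$, the density

$$
\sigma=\rho+\varepsilon\big(1_{A_-}/|A_-|-1_{A_+}/|A_+|\big)
$$

lies pointwise between $\rho$ and $g$. So $H(\sigma)<H(\rho)$, contradicting local minimality.

Thus $\rho=g$, which is positive and continuous. The second variation gives $B_\rho(h)\ge0$ for bounded $h\in L_0^2$, and then for all $h\in L^2_0$ by density.

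Now let $\rho$ be a stable state. Since $d\ge3$, the variable $p\cdot q$ has a bounded density on $[-1,1]$. Also $\int_{-1}^1|(t^{2n})'|\,dt=2$. So the $n$-th term of the series for $K\rho$ has $C^1$ norm at most $C_d\,c_n\|\rho\|_\infty$. Hence $K\rho$ and $\rho$ are $C^1$.

The operator $K$ commutes with rotations, so differentiating (3) gives $(L_{ij}\rho)/\rho=KL_{ij}\rho$. Pairing with $L_{ij}\rho$ gives the last claim. ∎

## 3. The second moment determines a stable state

We first note that a stable state satisfies

$$
\operatorname{Var}_\rho(Kh)\le\langle h,Kh\rangle\qquad\text{for all }h\in L^2 . \tag{5}
$$

To see this, put $v=Kh$ and $g=\rho\,(v-\int v\rho)\in L_0^2$. Stability gives $\langle g,Kg\rangle\le\int g^2/\rho=\operatorname{Var}_\rho(v)$. By Cauchy–Schwarz for the nonnegative form (4),

$$
\operatorname{Var}_\rho(v)=\langle g,Kh\rangle\le\operatorname{Var}_\rho(v)^{1/2}\langle h,Kh\rangle^{1/2},
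$$

which proves (5).

The next lemma says that the difference of two stable states is a ground state of a linear problem.

**Lemma 6.** *Let $\rho_1\ne\rho_2$ be stable states, and put*

$$
f=\rho_1-\rho_2,\qquad V=\int_0^1\rho_1^{\,s}\rho_2^{\,1-s}\,ds .
$$

*Then $B_V(f)=0$, and $B_V\ge0$ on $L_0^2$.*

*Proof.* We have $f/V=\log\rho_1-\log\rho_2=Kf+\text{const}$. Therefore $B_V(f,h)=0$ for all $h\in L_0^2$. In particular $B_V(f)=0$, and $\langle f,Kf\rangle=\int f^2/V>0$.

Let $h\in L_0^2$. Subtracting a multiple of $f$ from $h$ does not change $B_V(h)$, so we may assume that $\langle f,Kh\rangle=0$. Then $v=Kh$ has the same mean $m$ under $\rho_1$ and under $\rho_2$.

The weighted arithmetic–geometric mean inequality gives $V\le(\rho_1+\rho_2)/2$. By (5),

$$
\int V(v-m)^2\le\tfrac12\operatorname{Var}_{\rho_1}(v)+\tfrac12\operatorname{Var}_{\rho_2}(v)\le\langle h,Kh\rangle .
$$

Since $h$ has mean zero,

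$$
2\langle h,Kh\rangle=2\int h(v-m)\le\int\frac{h^2}{V}+\int V(v-m)^2\le\int\frac{h^2}V+\langle h,Kh\rangle .
$$

Hence $B_V(h)\ge0$. ∎

**Lemma 7.** *Let $V$ be positive and continuous, with $B_V\ge0$ on $L_0^2$. If $f\in L_0^2$ satisfies $B_V(f)=0$ and $M_1(f)=0$, then $f=0$.*

*Proof.* Put $m_n=|M_n(f)|^2$. We have

$$
\sum_{i,j}(p_ip_j)^2=1,\qquad\sum_{i,j}|M_n(p_ip_jf)|^2=m_{n+1}.
$$

So by (4),

$$
\begin{aligned}
\sum_{i,j=1}^dB_V(p_ip_jf)-B_V(f)&=\sum_{n\ge1}c_n(m_n-m_{n+1})\\
&=c_1m_1-\sum_{n\ge2}(c_{n-1}-c_n)\,m_n .
\end{aligned}\tag{6}
$$

The series converge absolutely because $m_n\le\|f\|_1^2$.

The condition $M_1(f)=0$ says exactly that each $p_ip_jf$ has mean zero. The left side of (6) is therefore nonnegative. On the right, $m_1=0$ and $c_{n-1}\ge c_n$. It follows that $m_n=0$ whenever $c_{n-1}>c_n$.

Suppose $c_k>0$. Since $c_n\to0$, there is an $n>k$ with $c_{n-1}>c_n$. Then $M_n(f)=0$, and so $M_k(f)=0$. Thus (4) gives $\langle f,Kf\rangle=0$, and $B_V(f)=0$ becomes $\int f^2/V=0$. ∎

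**Proof of Theorem 2.** If two distinct stable states had the same second moment, Lemmas 6 and 7 would show that their difference is zero. ∎

## 4. Axisymmetry

Fix a stable state $\rho$, and choose coordinates in which $M_1(\rho)$ is diagonal. Reflecting one coordinate gives another stable state with the same second moment. By Theorem 2, **$\rho$ is even in each coordinate**.

Let $N=\{h\in L_0^2:B_\rho(h)=0\}$. Since $B_\rho\ge0$ on $L_0^2$, each $h\in N$ is $B_\rho$-orthogonal to $L^2_0$. So $N$ is a linear space, and each $h\in N$ satisfies

$$
h=\rho\,(Kh+\text{const}). \tag{7}
$$

In particular the elements of $N$ are continuous.

For $i\ne j$, let $X_{ij}\subset L_0^2$ consist of the functions that are odd in $p_i$, odd in $p_j$, and even in every other coordinate. Lemma 5 gives

$$
L_{ij}\rho\in N\cap X_{ij}. \tag{8}
$$

Let $\Omega=\{p\in S^{d-1}:p_l>0\text{ for all }l\}$.

**Lemma 8.** *A nonzero $h\in N\cap X_{ij}$ is either strictly positive on $\Omega$ or strictly negative on $\Omega$.*

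*Proof.* For $h\in X_{ij}$ we have $(Kh)(p)=\int_\Omega K_{ij}(p,q)h(q)\,dq$, where

$$
K_{ij}(p,q)=\sum_{\varepsilon\in\{\pm1\}^d}\varepsilon_i\varepsilon_j\,K\Big(\sum_l\varepsilon_lp_lq_l\Big).
$$

Expand each power in (2). The sum over $\varepsilon$ either removes a monomial or multiplies it by $2^d$. Hence

$$
K_{ij}(p,q)\ge2^{d+1}c_1\,p_ip_jq_iq_j>0\qquad\text{on }\Omega\times\Omega .
$$

If $h$ took both signs on $\Omega$, then $\tilde h=|h|\operatorname{sgn}(p_ip_j)\in X_{ij}$ would satisfy $B_\rho(\tilde h)<B_\rho(h)=0$, contrary to stability. So $h$ has one sign on $\Omega$.

The constant in (7) vanishes by oddness. The equation $h=\rho Kh$ then makes the sign strict. ∎

We use Riesz's rearrangement inequality on the line [7, Theorem 3.7] in the following form. Let $u,w,k$ be nonnegative bounded functions of compact support, with $k$ even and nonincreasing on $[0,\infty)$. Then

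$$
\iint u(x)k(x-x')w(x')\,dx\,dx'\le\iint u^*(x)k(x-x')w^*(x')\,dx\,dx',
$$

where $*$ denotes the symmetric decreasing rearrangement.

**Lemma 9.** *Let $i,j,k$ be distinct indices. If $L_{ij}\rho<0$ on $\Omega$, then $N\cap X_{jk}=\{0\}$.*

*Proof.* Relabel so that $(i,j,k)=(1,2,3)$. Write

$$
p=(r\cos\varphi,\ r\sin\varphi,\ y),\qquad y=(p_3,\dots,p_d),\qquad r=\sqrt{1-|y|^2}.
$$

In these coordinates $dp$ is a constant multiple of $d\varphi\,dy$, and $L_{12}=\partial_\varphi$. The function $\rho(\cdot,y)$ is even and $\pi$-periodic. By hypothesis, for almost every $y$ it is strictly decreasing on $[0,\pi/2]$.

*Step 1: a reduced kernel.* Let $Y\subset L_0^2$ consist of the functions that are odd in $p_3$ and satisfy $g(\varphi+\pi,y)=-g(\varphi,y)$. Then $X_{23}\subset Y$. Put $D=\{y:|y|<1,\ p_3>0\}$.

For $g\in Y$ and any interval $I$ of length $\pi$,

$$
\tfrac14B_\rho(g)=\int_{I\times D}\frac{g^2}{\rho}\,dp-\iint_{(I\times D)^2}A_{y,y'}(\varphi-\varphi')\,g(p)g(p')\,dp\,dp'. \tag{9}
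$$

Here, with $\tau=\sum_{l\ge4}p_lp_l'$,

$$
\begin{aligned}
A_{y,y'}(\psi)&=\sum_{\varepsilon,\delta=\pm1}\varepsilon\delta\,K(\varepsilon rr'\cos\psi+\delta p_3p_3'+\tau)\\
&=4\sum_{n\ge1}c_n\sum_{\substack{a,b\ \mathrm{odd}\\a+b\le2n}}\frac{(2n)!}{a!\,b!\,(2n-a-b)!}\,(rr'\cos\psi)^a(p_3p_3')^b\,\tau^{2n-a-b}.
\end{aligned}
$$

The series converges absolutely because $rr'+p_3p_3'+|\tau|\le1$. Every exponent of $\tau$ is even, and every exponent of $\cos\psi$ is odd. So $A_{y,y'}$ is a nondecreasing function of $\cos\psi$. That is, it is even in $\psi$ and nonincreasing on $[0,\pi]$.

*Step 2: a competitor.* Suppose that $0\ne h\in N\cap X_{23}$. By Lemma 8 we may take $h>0$ on $\Omega$. Then $h\ge0$ on $(0,\pi)\times D$.

Put $I_0=(-\pi/2,\pi/2)$. For $y\in D$, define $g(\cdot,y)$ on $I_0$ to be the symmetric decreasing rearrangement of $h(\cdot,y)1_{(0,\pi)}$. Extend $g$ to an element of $Y$. We compare (9) for $h$ with $I=(0,\pi)$ to (9) for $g$ with $I=I_0$.

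*Step 3: the double integral does not decrease.* For each pair $y,y'$, apply Riesz's inequality with the kernel $\big(A_{y,y'}-A_{y,y'}(\pi)\big)1_{[-\pi,\pi]}$. The constant $A_{y,y'}(\pi)$ contributes equally for $g$ and $h$, because rearrangement preserves the integral in $\varphi$. So the double integral in (9) is at least as large for $g$ as for $h$.

*Step 4: the single integral strictly decreases.* The functions $h^2$ and $\rho$ are $\pi$-periodic in $\varphi$. So we may compute the single integral for $h$ over $I_0$ as well. On $I_0$, the functions $h^2(\cdot,y)$ and $g^2(\cdot,y)$ are equimeasurable.

For almost every $y$, the weight $1/\rho(\cdot,y)$ is strictly increasing in $|\varphi|$ on $I_0$. Among subsets of $I_0$ of a given measure, the centred interval is therefore the unique minimizer of $\int d\varphi/\rho$, up to null sets.

The superlevel sets of $g^2(\cdot,y)$ are centred intervals. On the other hand, $h$ is continuous and $h(0,y)=0$. So for almost every $y$ and all small $t>0$, the set $\{h^2(\cdot,y)>t\}$ has positive measure and misses a neighbourhood of $0$. Integrating over $t$ and $y$ gives

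$$
\int_{I_0\times D}\frac{g^2}\rho\,dp<\int_{I_0\times D}\frac{h^2}\rho\,dp .
$$

Steps 3 and 4 give $B_\rho(g)<B_\rho(h)=0$, which contradicts stability. ∎

**Proof of Theorem 1.** By Lemma 5 it suffices to treat a stable state $\rho$, in the coordinates chosen above.

If $\rho$ is not constant, some $L_{ij}\rho$ is nonzero. By (8), Lemma 8 and the identity $L_{ji}=-L_{ij}$, we may relabel so that $L_{12}\rho<0$ on $\Omega$. Lemma 9 and (8) then give

$$
L_{2k}\rho=0\qquad(3\le k\le d).
$$

So $\rho$ is invariant under rotations in each coordinate plane $(2,k)$. Successive rotations in these planes carry any $p$ to $(p_1,\sqrt{1-p_1^2},0,\dots,0)$. Hence $\rho(p)=R(p_1)$, with $R$ even and $C^1$ on $(-1,1)$. Finally $L_{12}\rho=-p_2R'(p_1)$, so $R'>0$ on $(0,1)$.

For (1) we have $K(t)=\kappa(1-\sqrt{1-t^2})$. Let $h(p)=P_2(p_1)$, where $P_2(t)=(3t^2-1)/2$. The Funk–Hecke formula says that a kernel $K$ on $S^2$ acts on spherical harmonics of degree $l$ as multiplication by $\frac12\int_{-1}^1KP_l\,dt$. Since $\int_{-1}^1\sqrt{1-t^2}\,P_2(t)\,dt=-\pi/16$, we get

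$$
B_1(h)=(1-\kappa\pi/32)\|h\|_2^2 .
$$

The constant state is therefore not stable when $\kappa>32/\pi$. ∎

## 5. The null space

**Proof of Theorem 3.** The space $N$ is invariant under the group $G=\{O\in O(d):Oe_1=\pm e_1\}$. By Lemma 7 with $V=\rho$, the map $M_1$ is injective on $N$. Its values are traceless symmetric matrices.

Let $h\in N$ and $2\le j<k$. The function

$$
2^{-d}\sum_{\varepsilon\in\{\pm1\}^d}\varepsilon_j\varepsilon_k\,h(\varepsilon_1p_1,\dots,\varepsilon_dp_d)
$$

lies in $N\cap X_{jk}$. Since $L_{1j}\rho<0$ on $\Omega$, it vanishes by Lemma 9. Integrating it against $p_jp_k$ gives $M_1(h)_{jk}=0$.

The same holds for $h\circ O$ for every $O\in G$. So the block of $M_1(h)$ on $e_1^\perp$ is diagonal in every orthonormal basis, and is therefore a multiple of the identity.

By parity and Lemma 8, $M_1(L_{1j}\rho)$ is a nonzero multiple of $e_1\otimes e_j+e_j\otimes e_1$. After subtracting rotation modes from $h$, we may therefore assume that $M_1(h)$ is a multiple of $e_1\otimes e_1-\mathrm{Id}/d$.

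By injectivity, such functions $h$ form a space of dimension at most one. Each is $G$-invariant, because $M_1(h\circ O)=M_1(h)$. ∎

## 6. Uniqueness for Onsager's kernel

In this section $d=3$ and $K(t)=\kappa(1-\sqrt{1-t^2})$. The variable $z=p_1$ is uniformly distributed on $[-1,1]$.

**Lemma 10.** *Let $\rho_1=R_1(z)$ and $\rho_2=R_2(z)$ be distinct stable states. After exchanging them if necessary,*

$$
\int_z^1R_1\ge\int_z^1R_2\quad(0\le z\le1),\qquad\langle\rho_1,K\rho_1\rangle>\langle\rho_2,K\rho_2\rangle .
$$

*Proof.* Define

$$
J(t)=-\big((1-t^2)K'(t)\big)'=\kappa\Big(\frac1{\sqrt{1-t^2}}-2\sqrt{1-t^2}\Big)=-\kappa+\sum_{n\ge1}b_nt^{2n}.
$$

All the $b_n$ are positive, and the series converges in $L^1(-1,1)$ by monotone convergence.

Since $(1-t^2)K'$ vanishes at $\pm1$, two integrations by parts give $\int JP_l=l(l+1)\int KP_l$ for every Legendre polynomial $P_l$. By the Funk–Hecke formula, the operator with kernel $J$ equals $-\Delta K$ on $L^2(S^2)$.

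Let $\Xi$ be any odd Lipschitz function on $[-1,1]$ with $\Xi(1)=0$. Put

$$
h_\Xi=-\Xi'(z)\in L_0^2,\qquad\eta_\Xi=\frac{p_2\,\Xi(z)}{1-z^2}\in X_{12}.
$$

Let $\Phi(z)$ be a primitive of the bounded function $\Xi/(1-z^2)$. Then $-\Delta\Phi=h_\Xi$ weakly. Also $L_{12}\Phi=-\eta_\Xi$ and $L_{23}\Phi=0$, while $L_{13}\Phi$ is a rotation of $L_{12}\Phi$. Since $\Delta=\sum_{i<j}L_{ij}^2$, expansion in spherical harmonics gives

$$
\langle h_\Xi,Kh_\Xi\rangle=\sum_{i<j}\langle L_{ij}\Phi,JL_{ij}\Phi\rangle=2\sum_{n\ge1}b_n|M_n(\eta_\Xi)|^2. \tag{10}
$$

By parity, each entry of $M_n(\eta_\Xi)$ either vanishes for all $\Xi$ or equals $8\int_\Omega p^\alpha\eta_\Xi\,dp$ for a monomial $p^\alpha$.

Replace $\Xi$ by $\operatorname{sgn}(z)|\Xi|$. This leaves $h_\Xi^2$ unchanged almost everywhere, and it does not decrease any term on the right of (10). If $\Xi$ changes sign on $(0,1)$, the term $n=1$ strictly increases.

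Now take $f$ and $V$ from Lemma 6, and let $\Xi(z)=\int_z^1(R_1-R_2)$. This function is odd, because $R_1-R_2$ is even with mean zero. Also $h_\Xi=f$. If $\Xi$ changed sign on $(0,1)$, the replacement would make $B_V$ negative, contrary to Lemma 6. So we may assume that $\Xi\ge0$ on $[0,1]$, which is the first claim.

By (3) and an integration by parts,

$$
\langle\rho_1,K\rho_1\rangle-\langle\rho_2,K\rho_2\rangle=\int f\log(\rho_1\rho_2)\,dp=\int_0^1\Xi\,\big(\log(R_1R_2)\big)'\,dz .
$$

By Theorem 1, at least one of the states is prolate, and the other is prolate or constant. So the derivative is positive on $(0,1)$. Since $\Xi\not\equiv0$, the integral is positive. ∎

**Proof of Theorem 4.** We use the standard envelope argument, as in [1, Theorem 3.3]. The minimum $m(\kappa)$ of (1) is an infimum of affine functions of $\kappa$. It is therefore concave, and differentiable outside an at most countable set.

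If $\rho$ is a minimizer at $\kappa$, its affine function touches $m$ from above at $\kappa$. At a point of differentiability this forces

$$
\tfrac12\iint|p\times q|\,\rho(p)\rho(q)\,dp\,dq=m'(\kappa).
$$

So all minimizers at $\kappa$ have the same interaction energy. By Theorem 1, any two can be rotated to have axis $e_1$. By Lemma 10 they then coincide. ∎

## 7. A hypothesis on the kernel is necessary

For general kernels, the answer to Ball's question is negative. Replace $|p\times q|$ in (1) by $k(p\cdot q)$, where $k(t)=2t^2-t^4$. Then $k(t)\ge t^2$, with equality only when $t^2\in\{0,1\}$. For every probability measure $\mu$ on $S^2$,

$$
\iint k\,d\mu\,d\mu\ge\Big|\int p\otimes p\,d\mu\Big|^2\ge\frac13 .
$$

Equality holds exactly when $\mu$ gives mass $1/3$ to each of three orthogonal lines. No such measure is axisymmetric.

Entropy is nonnegative, and densities of finite entropy are weakly dense among probability measures. Hence every weak limit of global minimizers as $\kappa\to\infty$ attains this equality. Axisymmetric probability measures form a weakly closed set, since the set of axes is compact. So for this kernel and all large $\kappa$, no global minimizer is axisymmetric.
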